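\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1in]{geometry}
\newcommand{\IC}{\mathbb{C}}
\newcommand{\IQ}{\mathbb{Q}}
\newcommand{\IP}{\mathbb{P}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\tr}{\operatorname{Tr}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\eps}{\varepsilon}
\theoremstyle{plain}
\newtheorem*{mainthm}{Main Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{thm}[lem]{Theorem}
\newtheorem{prop}[lem]{Proposition}
\newtheorem{cor}[lem]{Corollary}

\begin{document}

\title{Finite Braid Group Orbits and Complex Reflections}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the finite braid group orbits of irreducible tuples of pseudo-reflections, of any length and in any dimension, up to finitely many exceptional families. After a middle convolution, all the others come from finite complex reflection groups or from branched covers of genus zero. This gives a converse, in all dimensions, to Boalch's construction of finite branching solutions of the sixth Painlev\'e equation.
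\end{abstract}

\maketitle

\section{Introduction}

A tuple of matrices generating a finite group has a finite orbit under the braid group. The subject of this article is the converse statement, for tuples of \emph{pseudo-reflections}, that is, of invertible matrices $r$ such that $r-1$ has rank one. (They need not have finite order.) The braid group acts on conjugacy classes of $n$-tuples $(r_1,\dots,r_n)$ by
$$\beta_i:(r_i,r_{i+1})\mapsto(r_{i+1},\,r_{i+1}^{-1}r_ir_{i+1}).$$
This action describes the branching of solutions of Schlesinger's equations with rank one residues at the finite poles.

Boalch \cite{B03} showed that for $n=3$ these equations amount to the sixth Painlev\'e equation. He deduced that each triple of reflections generating a three-dimensional complex reflection group gives a finite branching solution, extending the work of Dubrovin--Mazzocco \cite{DM} on real groups. Lisovyy--Tykhyy \cite{LT} later listed all finite orbits for $n=3$, with the aid of a computer.

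For general $n$ two cases have been understood. Reflections with a symmetric Cartan matrix were treated by Michel \cite{Mi} and Stefanov \cite{St}. In dimension two, where every matrix is a scalar or a multiple of a pseudo-reflection, the classification was completed by Lam--Landesman--Litt \cite{LLL} and Bronstein--Maret \cite{BM}. In particular a Zariski dense finite orbit in $SL_2(\IC)$ has at most six non-scalar local monodromies. In higher dimension, fixed points in $PU(2,1)$ are studied in \cite{BLM}, but we know of no general classification.

Any converse must allow for two constructions. The first is middle convolution. It acts on irreducible tuples of pseudo-reflections through a one-parameter group of \emph{shifts}, which commute with the braid group but may change the dimension (see \cite{DR,B05} and Section 2).

For the second, take a tuple of monomial pseudo-reflections in $GL_d(\IC)$ whose underlying permutations generate the symmetric group $\mathfrak S_d$. Each member is diagonal or lies over a transposition, and the transpositions define a connected branched cover of $\IP^1$, of genus $g$ say. We call an irreducible tuple \emph{monomial of genus $g$} if it is the only non-trivial composition factor of such a tuple. The matrix entries define a rank one local system on the punctured cover. If $g=0$ this is determined by its local monodromies, so the orbit is finite whatever the entries are.

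Our main result is the following.

\begin{mainthm}
There are absolute constants $n_0$ and $C$ with the following property. An irreducible tuple of $n\ge2$ pseudo-reflections, in any dimension, has a finite braid group orbit if and only if one of the following holds:
\begin{enumerate}
\item[(i)] some shift of it generates a finite complex reflection group;
\item[(ii)] some shift of it is monomial of genus zero;
\item[(iii)] $n\le n_0$ and the orbit has at most $C$ points.
\end{enumerate}
The tuples in (iii) form finitely many algebraic families.
\end{mainthm}

Since the groups in (i) were classified by Shephard--Todd \cite{ST}, this is a complete classification for $n>n_0$. The proof does not use \cite{LT} or \cite{BM}. It also yields a necessary and sufficient arithmetic criterion for finiteness, valid for every $n$ when the local eigenvalues are roots of unity (Theorem \ref{crit}).

We do not obtain numerical values for $n_0$ and $C$, nor a list of the exceptional families. The two-dimensional case suggests that $n_0=6$ should suffice. We will show that it does not.

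The strategy of using Hodge theory to find a unitary middle convolution is due to \cite{LLL} in dimension two. The use of a very general isomonodromic deformation to constrain a Hodge filtration comes from \cite{LL}. Testing finiteness by definiteness at all Galois conjugates follows Beukers--Heckman \cite{BH}, and torsion points on curves already play a role in \cite{LT}.

Section 2 sets up the braid group action and Section 3 proves the arithmetic criterion. Section 4 bounds the size of the exceptional orbits, and Section 5 bounds the length of the exceptional tuples. Section 6 removes the assumption on the eigenvalues, and Section 7 gives an exceptional orbit with $n=7$.

\section{Braid group actions}

Write $r_i=1+e_i\otimes\alpha_i$, and put $u_{ij}=\alpha_i(e_j)$ and $t_i=1+u_{ii}\neq0$. The matrix $U=(u_{ij})$ is defined up to diagonal conjugation. We view it as a point of the affine quotient $X_n$, whose coordinate ring is generated by the $t_i^{-1}$ and the \emph{cyclic products}
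$$u_{i_1i_2}u_{i_2i_3}\cdots u_{i_ki_1}=\tr\,(r_{i_1}-1)\cdots(r_{i_k}-1).$$
Traces of words in the $r_i$ are integer polynomials in these generators.

Conversely $U$ defines a tuple on $W=\IC^n$, with $e_i$ the standard basis and $\alpha_i$ the rows of $U$, and hence a tuple on $V=W/\ker U$. Call $U$ \emph{connected} if the directed graph of its non-zero entries is strongly connected. For $n\ge2$, the map $U\mapsto V$ identifies the open set of connected points of $X_n$ with the set of conjugacy classes of irreducible tuples. The group generated by $U$ means the group generated on $V$.

Write $U=S_--S_+$, with $S_+$ unipotent upper triangular and $S_-$ lower triangular. On $W$ one has
$$c:=r_1\cdots r_n=S_+^{-1}S_-.$$
The \emph{shift} of $U$ by $\xi\in\IC^*$ is $U^\xi=\xi S_--S_+$. It multiplies $c$ and each $t_i$ by $\xi$. The braid $\beta_i$ acts by
$$(e_i,e_{i+1})\mapsto(e_{i+1},\,e_i-t_{i+1}^{-1}u_{i+1,i}\,e_{i+1}),\qquad
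(\alpha_i,\alpha_{i+1})\mapsto(\alpha_{i+1},\,\alpha_i+u_{i,i+1}\alpha_{i+1}).$$
These changes of basis are the same for all shifts, and they take $S_\pm$ to the new $S_\pm$. Thus shifts commute with braids (cf.\ \cite{B05}).

A \emph{subsystem} of $U$ is a principal submatrix $U_I$ of any point in its orbit. We write $c_I$ for the corresponding product. Any set of the $r_i$ can be moved to the front without being changed, so subsystems inherit finiteness of the orbit. Call $U$ \emph{quasi-unipotent} if the $t_i$ and the eigenvalues of $c$ are roots of unity.

\begin{lem}\label{int}
If $U$ is quasi-unipotent with finite orbit, then all its subsystems are quasi-unipotent and its cyclic products are algebraic integers.
\end{lem}

\begin{proof}
For the first assertion it suffices, by induction, to treat $c'=r_1\cdots r_{n-1}$. Let $A\subset\operatorname{End}W$ be the algebra generated by $r_1,\dots,r_{n-1}$. Suppose $m$ is an eigenvalue of $c'$ which is not a root of unity, and let $\pi_m\in A$ be its spectral projector. As $m$ is not an eigenvalue of $c=c'r_n$, no left $m$-eigenvector of $c'$ kills $e_n$, and $\alpha_n$ kills no right one. So under $c'$ the vector $\pi_me_n$ generates $\pi_mW$, and $\alpha_n\pi_m$ generates its dual.

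Let $m'$ be another such eigenvalue, with $m/m'$ not a root of unity. The full twist on the first $n-1$ strands shows that, for $g\in A$,
$$\alpha_n(c'^{-k}gc'^ke_n)=\tr(g\,c'^kr_nc'^{-k})-\tr g$$
is periodic in $k$. For $g\in\pi_{m'}A\pi_m$ it is $(m/m')^k$ times a polynomial in $k$, so it vanishes. Hence $\pi_{m'}A\pi_m=0$. By Burnside's theorem, $m$ and $m'$ cannot occur in the same composition factor of the $A$-module $W$. On a factor containing $m$, the determinant of $c'$ is therefore a root of unity times a positive power of $m$. But it is also a product of some of the $t_i$, a contradiction.

It follows that the principal minors $\det U_I=\det(c_I-1)$ are algebraic integers. Suppose some cyclic product exceeds $1$ for a non-archimedean absolute value on $\IC$. Among the cycles whose entries have the largest geometric mean choose a shortest one, with vertex set $I$. No second cycle through all of $I$ has the same mean, for their union would decompose into cycles of that mean, one of them shorter. So $\det U_I$ has a single dominant term, and $|\det U_I|>1$. This is a contradiction.
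\end{proof}

Call $U$ \emph{Hermitian} if it is diagonally conjugate to
$$-\tau^{-1}H,\qquad H=b+b^*,$$
where $b$ is upper triangular and its diagonal part $\tau=\operatorname{diag}(\tau_i)$ is unitary. Call it \emph{positive} if one can take $H\ge0$. (For the Hermitian form on a general middle convolution see \cite{Ne}.) We view $b$ and $H$ as forms on $W$, antilinear in the first variable. The following facts are direct calculations.

\begin{itemize}
\item One has $t_i=-\tau_i^{-2}$, $c=-b^{-1}b^*$ and $\ker H=\ker(c-1)$. The $r_i$ preserve $H$, and $c$ preserves $b$.
\item If $U$ is connected then $b$ is unique, up to sign and rescaling the $e_i$ by numbers of modulus one.
\item Suppose an irreducible tuple with $|t_i|=1\neq t_i$ preserves a non-zero Hermitian form $h$. Then $U$ is Hermitian, with $H$ the Gram matrix of the $e_i$ scaled so that $|h(e_i,e_i)|=|1-t_i|$.
\item Shifting by $e^{-2\ii\phi}$, with $\phi$ real, replaces $b$ by $e^{\ii\phi}b$.
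\item Braids change the basis but not the form $b$. A consecutive pair $(e_i,e_j)$ becomes $(e_j,\,e_i-\tau_j\bar b_{ij}e_j)$ or $(e_j-\bar\tau_ib_{ij}e_i,\,e_i)$. We call the resulting bases \emph{distinguished}.
\end{itemize}

Thus positivity passes to subsystems, and it implies $|b_{ij}|\le2$. We say $e_i,e_j$ are \emph{joined} if $H_{ij}\ne0$.

If $U$ is connected, has integral cyclic products and has all its Galois conjugates positive, then it generates a finite group. Indeed only finitely many traces occur, and Burnside's theorem applies.

\begin{lem}\label{spread}
Let $U$ be connected and Hermitian, and let $\psi\neq0$ be a linear form on $W$. A braid of length bounded in terms of $n$ gives a distinguished basis on no member of which $\psi$ vanishes.
\end{lem}

\begin{proof}
Let $J$ be the set of basis vectors not killed by $\psi$. It suffices to enlarge $J$. Pass a vector $e_k\notin J$ across a neighbour in $J$, keeping the neighbour fixed. If they are joined then $J$ grows, and otherwise neither vector changes. So we may assume $J$ is an initial segment.

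Choose $e_k\notin J$ joined to a member of $J$. Move it, unchanged, to the front of the complement of $J$, and then continue through $J$. It leaves $\ker\psi$ at the first vector to which it is joined.
\end{proof}

\section{Positivity}

\begin{thm}\label{crit}
Let $U$ be connected and quasi-unipotent. Its orbit is finite if and only if its cyclic products are algebraic integers and, for each Galois conjugate $\sigma U$, there is a number $\xi_\sigma$ of modulus one such that $(\sigma U)^{\xi_\sigma}$ is positive.
\end{thm}

\begin{proof}
Suppose the conditions hold. On the whole orbit, the cyclic products of length at most $n$ are integers of a fixed number field with all conjugates at most $2^n$ in modulus. So the orbit is finite.

Conversely, suppose the orbit is finite. Integrality is Lemma \ref{int}. The hypotheses are Galois invariant, so it suffices to find a positive shift of $U$ itself. After shifting by a root of unity we may assume that no $t_i$ and no eigenvalue of $c$ equals $1$. Then $V=W$. For a configuration $a=(a_1,\dots,a_n)$, let $\mathbb V$ be the corresponding local system on $\IC\setminus\{a_i\}$.

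\smallskip
\emph{Step 1: $\mathbb V$ underlies a polarised complex variation of Hodge structure, for every $a$.}
Let $\Gamma$ be the stabiliser of $U$ in the pure braid group. Let $Y$ be the universal punctured line over the corresponding finite cover of configuration space. By Schur's lemma the representation of the fibre group $F_n$ extends to a projective representation of $\pi_1(Y)$.

This can be made linear. If $Z$ is the centraliser of the loop $\gamma_1$ around $a_1$, then $\pi_1(Y)=F_nZ$ and $F_n\cap Z=\langle\gamma_1\rangle$. Normalise each element of $Z$ to act on $e_1$ by $t_1^w$, where $w$ is its winding number around $z=a_1$.

An irreducible local system on $Y$ has a tame, pure imaginary pluriharmonic metric \cite{Mo}. Multiplying its Higgs field by $s$, with $|s|=1$, gives a continuous family of local systems on $Y$. Restrict them to a fibre and apply Simpson's correspondence \cite{Si}. The Higgs bundles are stable, and their residues are nilpotent because the local eigenvalues have modulus one. Scaling changes neither the parabolic weights nor the Jordan types. So we obtain irreducible tuples with the same local conjugacy classes, all fixed by $\Gamma$.

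By Lemma \ref{int} their cyclic products are algebraic, and hence independent of $s$. The Higgs bundle on the fibre is thus fixed by scaling, and so comes from a variation of Hodge structure \cite{Si}.

\smallskip
\emph{Step 2: sections of least growth.}
Sections of the flat bundle are multivalued $V$-valued functions $f(z)$, which are multiplied by $r_i$ around $a_i$ and by $c$ around a large circle. Near $a_i$ write $f=f_0+f_1e_i$, where $f_0$ takes values in $\ker\alpha_i$.

Given $\ell=(\ell_i)$ with $e^{2\pi\ii\ell_i}=t_i$, let $L(\ell)$ be the space of sections of moderate growth at $\infty$ for which $f_0$ and $(z-a_i)^{-\ell_i}f_1$ are holomorphic at every $a_i$. Call $f$ \emph{sharp} at $a_i$ if the latter function does not vanish there. The \emph{order} of $f$ is the least $\nu$ such that $f=O(|z|^{\nu+\eps})$ on sectors at $\infty$, for all $\eps>0$.

The elements of $L(\ell)$ of order at most $\nu$ are the sections of a vector bundle on $\IP^1$ varying holomorphically with $a$. Only countably many bundles arise in this way from $\mathbb V$ and its dual. Fix a point $a$ near which each has constant $h^0$, so that their sections extend to nearby $a$.

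Let $M$ be the space spanned by the elements of $L(\ell)$ of least order. We claim that some $f\in M$ is sharp at $a_1$. If not, the same holds at all nearby $a$, and so $\partial/\partial a_1$ preserves families of sections in $M$. Differentiating repeatedly shows that $f_1$ vanishes to infinite order at $a_1$, for all $f\in M$. By analytic continuation, $\alpha_1(gf(z))=0$ for every $g$ in the monodromy group. Irreducibility gives $f=0$, which proves the claim.

\smallskip
\emph{Step 3: the Hodge filtration has at most two steps.}
Let the Hodge filtration be $0\ne F^N\subset\dots\subset F^1\subsetneq F^0$. If $N=0$ then $U$ is positive, so suppose $N\ge1$. Marking the dual variation by a check, we have $\check F^p=\operatorname{Ann}F^{N+1-p}$. Let $\epsilon_i\in(-1,0)$ be the exponent of $t_i$, and put $\check\epsilon_i=-1-\epsilon_i$. The Hodge bundles extend to subbundles of the Deligne lattices \cite{Sc,SS}.

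Let $p_i$ be the largest $p$ such that $F^p$ has a local section which is sharp at $a_i$ for the exponent $\epsilon_i$, and define $\check p_i$ similarly. The pairing of two such sections has a pole, so $p_i+\check p_i\le N$. By Griffiths transversality, applied to successive derivatives,
$$F^N\cap L(\epsilon)\subset L(\ell),\qquad \check F^N\cap\check L(\check\epsilon)\subset\check L(\check\ell),$$
where $\ell_i=\epsilon_i+N-p_i$ and $\check\ell_i=\check\epsilon_i+p_i$. Note that $\ell_i+\check\ell_i=N-1$.

By the Birkhoff--Grothendieck theorem, $F^N\cap L(\epsilon)$ has a $\IC[z]$-basis $\{f^{(j)}\}$ splitting the filtration by order. Let $\nu_j$ be the order of $f^{(j)}$. The quotient line bundle generated by $f^{(j)}$ has weights in $(-1,0]$ at the $a_i$, so its parabolic degree is at most $-\nu_j$. The graded Higgs bundle is stable of degree zero \cite{Si}, so every quotient of $F^N$ has positive parabolic degree. Hence $\nu_j<0$, and likewise $\check\nu_j<0$.

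Let $\nu,\check\nu<0$ be the least orders occurring in $L(\ell)$ and $\check L(\check\ell)$. By Step 2 they are attained by sections $f,\check f$ sharp at $a_1$. Extend $f$ to nearby $a$ and consider
$$\bigl\langle\partial_{a_1}\partial_z^{N-1}f,\ \check f\bigr\rangle.$$
This function of $z$ is single-valued, has a simple pole at $a_1$ and no other finite pole, and has order at most $\nu+\check\nu-N+1<0$. It is therefore a non-zero multiple of $1/(z-a_1)$. We conclude that
$$N=1\qquad\text{and}\qquad\nu+\check\nu\ge-1 .$$

\emph{Step 4: the positive shift.}
Choose $b$ so that $H$ is the polarisation, positive on $F^1$. Decompose $V=\bigoplus V_\mu$, with $\nu\le\mu<\nu+1$, where $c=e^{2\pi\ii(\mu+K)}$ on $V_\mu$ and $K$ is nilpotent. The summands are $H$-orthogonal, and $\mu\neq0$.

The limit Hodge filtration $F_{\lim}$ at $\infty$ is spanned by the leading coefficients of the $f^{(j)}$, and $\nu\le\nu_j<0$. Its annihilator is spanned by those of the $\check f^{(j)}$, and $0<-\check\nu_j\le\nu+1$. So $V_\mu\subset F_{\lim}$ if $\nu<\mu<0$, and $V_\mu\cap F_{\lim}=0$ if $\mu>0$.

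The limit mixed Hodge structure of a weight one variation is polarised \cite{Sc,SS}. It follows that $K=0$ and $H>0$ on the summands of the first kind, and that $K=0$ and $H<0$ on those of the second. On $V_\nu$ we have $K^2=0$ and $H(K\cdot,\cdot)\ge0$. The last sign is that of the nilpotent orbit: for $v\in F_{\lim}$ and $|z|$ large,
$$H(z^Kv,z^Kv)=H(v,v)+2\log|z|\,H(Kv,v)>0.$$

Now take $\phi=\pi(\nu+1)$. Since $b^*=-bc$, on $V_\mu$ we have
$$e^{\ii\phi}b+e^{-\ii\phi}b^*=H\cdot g(\mu+K),\qquad g(\mu)=\frac{\sin\pi(\mu-\nu)}{\sin(-\pi\mu)}.$$
The function $g$ is positive on $(\nu,0)$ and negative on $(0,\nu+1)$, and $g(\nu+K)$ is a positive multiple of $K$. So this form is positive semi-definite.
\end{proof}

Call $U$ \emph{elliptic} if $c_I$ is diagonalisable for every subsystem. The next result extends to all dimensions the phenomenon found in \cite{LLL}.

\begin{cor}\label{par}
If $U$ is connected and quasi-unipotent, has finite orbit and is not elliptic, then a shift of $U$ generates a finite group.
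\end{cor}

\begin{proof}
Shift by a root of unity so that some $c_I$ has a non-trivial Jordan block with eigenvalue $1$. For a positive matrix, $c$ is unitary modulo $\ker(c-1)$, so $1$ is the only eigenvalue at which such a block can occur. Hence $\xi_\sigma=1$ for all $\sigma$.
\end{proof}

\section{Pairs of reflections}

In this section $U$ is connected, quasi-unipotent and elliptic, with finite orbit. By Theorem \ref{crit} it is Hermitian. For $i<j$, the eigenvalues $m,m'$ of $c_{\{i,j\}}$ satisfy $m+m'=t_i+t_j+u_{ij}u_{ji}$ and $mm'=t_it_j$. Consequently
\begin{equation}\label{x}
x_{ij}:=2\re(\tau_i/\tau_j)-|b_{ij}|^2=\eta+\eta^{-1},\qquad\eta^2=m/m',
\end{equation}
and $\eta$ is a root of unity. Call a joined pair \emph{large} if $m/m'$ has order greater than $44$, and \emph{small} otherwise. For small pairs, $x_{ij}$ lies in a fixed finite set.

We use the theorem of Beukers--Smyth \cite{BS}: a Laurent polynomial in two variables, whose Newton polygon has area $A>0$, has at most $22A$ zeros in roots of unity unless it has a binomial factor.

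\begin{lem}\label{large}
Suppose $(e_1,e_2)$ is a large pair in a subsystem, and let $v,v'$ be the eigenvectors of $c_{\{1,2\}}$ in its span. Then each connected component of the remaining basis vectors is orthogonal to $v$ or to $v'$.
\end{lem}

\begin{proof}
By Lemma \ref{spread}, applied to $b(v,\cdot)$ on the component, it suffices to show that a single vector $e_3$ cannot pair non-trivially with both $v$ and $v'$. Suppose it does.

Since $b_{12}\neq0$, neither $e_1$ nor $e_2$ is an eigenvector. Powers of the full twist replace $e_2$ by $c_{\{1,2\}}^ke_2$, up to a scalar of modulus one. They therefore replace $|b_{23}|$ by $|p+p'w|$, where $pp'\ne0$ and $w$ runs over the powers of $m/m'$. By \eqref{x}, the curve
$$\eta+\eta^{-1}=2\re(\tau_2/\tau_3)-|p|^2-|p'|^2-\bar pp'w-p\bar p'w^{-1}$$
has more than $44$ points $(\eta,w)$ in roots of unity. Its Newton polygon has area $2$, so it has a binomial factor. Substituting a parametrisation of that factor shows that the constant term vanishes and $|pp'|=1$. As $|p|^2+|p'|^2\ge2$, this forces $\tau_2=\tau_3$ and $|p|=|p'|=1$. In the same way $\tau_1=\tau_3$.

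Shift so that these three $\tau_i$ equal $1$, and rescale so that $b_{12}>0$. By \eqref{x} we have $b_{12}<2$. Thus $e_1,e_2$ are vectors of squared length $2$ in a Euclidean plane, and we may take $v,v'$ orthonormal and complex conjugate. The equalities $|p|=|p'|=1$ say that, after rescaling $e_3$, it pairs with this plane as a real vector of squared length $2$ does.

So $H$ has rank two on the triple, and the three $r_i$ act on the quotient by $\ker H$ as real reflections of a plane. Their product has the eigenvalue $1$ there. Since $\ker H=\ker(c_{\{1,2,3\}}-1)$, there is a Jordan block, contrary to ellipticity.
\end{proof}

\begin{prop}\label{size}
The size of the orbit of $U$ is bounded in terms of $n$.
\end{prop}

\begin{proof}
First, the number of values of $|b_{ij}|$ on the orbit is bounded in terms of $n$. For small pairs this follows from \eqref{x}.

Given a large pair, move it to the front. By Lemma \ref{large} the other basis vectors split into mutually orthogonal sets $I$ and $I'$, orthogonal to $v'$ and to $v$ respectively. Also $b(v,v')=b(v',v)=0$, because $c_{\{1,2\}}$ preserves $b$. Hence the span of $v$ and $I$ is an orthogonal summand for $b$, and $c$ preserves it. The determinant of $c$ on this summand is $m\prod_{i\in I}t_i$, and is also a product of eigenvalues of $c$. This leaves at most $4^n$ possibilities for $m$, which proves the first assertion.

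Next apply Lemma \ref{spread} to $b(e_1,\cdot)$ on each component of $\{e_2,\dots,e_n\}$. A braid of bounded length takes any point of the orbit to one at which $e_1$ is joined to all other basis vectors. At such a point rescale so that all $b_{1j}>0$ for $j>1$. For $1<j<k$, the numbers $|b_{jk}|$ and $|b_{1k}-\bar\tau_jb_{1j}b_{jk}|$ have boundedly many values, and with $b_{1j},b_{1k},\tau_j$ they leave at most two choices for $b_{jk}$. So there are boundedly many such points.
\end{proof}

\section{Long tuples}

We keep the hypotheses of Section 4. The aim is to show that for large $n$ the shifts $\xi_\sigma$ can be taken to be the conjugates of a single root of unity. We let $\sigma$ run through the Galois group of a number field containing the cyclic products and the eigenvalues of all subsystems. Throughout, ``$n$ is large'' means larger than a bound independent of $U$.

\begin{lem}\label{clique}
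Given $k$, if $n$ is large there is a subsystem with $k$ members in which $b_{ij}=f_ig_j\ne0$ for all $i<j$, for suitable numbers $f_i,g_j$.
\end{lem}

\begin{proof}
As above we may assume that $e_1$ is joined to all the other $e_j$. If $s$ of these are pairwise unjoined, then Bessel's inequality for a positive shift gives $\sum|\sigma(u_{1j}u_{j1})|\le4$, for every $\sigma$. Each $u_{1j}u_{j1}$ is a non-zero algebraic integer, so averaging over $\sigma$ gives $s\le4$. By Ramsey's theorem there is a large set of pairwise joined basis vectors.

For $i<j<l$ in this set, consider the four pairs $(e,e_l)$, where $e$ is one of
$$e_i,\qquad e_j,\qquad e_i-\tau_j\bar b_{ij}e_j,\qquad e_j-\bar\tau_ib_{ij}e_i .$$
Each is a subsystem. Colour the triple by recording whether $\tau_i=\pm\tau_j$, whether each of these pairs is unjoined, large or small, and the value \eqref{x} for the small ones. Pass to a large set on which the colour is constant.

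Suppose one of the four pairs is large. Form the corresponding $e$ from the first two vectors of the set, and apply Lemma \ref{large} to $e$, $e_l$ and the $e_{l'}$ with $l'>l$. This gives $b_{ll'}=f_l\,b(e,e_{l'})$, as required.

Otherwise we claim that, for fixed $i<j$, the ratio $b_{jl}/b_{il}$ takes at most four values as $l$ varies. This is clear if one of the pairs is unjoined. If all four are small, put $w=b_{ij}b_{jl}\bar b_{il}$. By \eqref{x}, the quantities
$$|b_{il}|^2-2\re(\tau_l/\tau_i),\quad|b_{jl}|^2-2\re(\tau_l/\tau_j),\quad
\re\bar\tau_i(w-|b_{ij}|^2\tau_l),\quad\re\bar\tau_j(w-|b_{ij}|^2\tau_l)$$
are independent of $l$.

If all the $\tau$'s agree up to sign, there are two choices for $\tau_l$, and then at most two for $w$. If $\tau_i\neq\pm\tau_j$, then $w-|b_{ij}|^2\tau_l$ is independent of $l$. In the equation $|w|^2=|b_{ij}|^2|b_{il}|^2|b_{jl}|^2$, the left side then has degree at most one in $\tau_l^{\pm1}$, and the right side has degree two. This leaves at most four choices for $\tau_l$. Since $b_{jl}/b_{il}=w/(b_{ij}|b_{il}|^2)$, the claim follows.

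A further application of Ramsey's theorem makes the ratio independent of $l$, which proves the lemma.
\end{proof}

\begin{lem}\label{near}
Given $\eps>0$, if $n$ is large there is a root of unity $\xi$ such that $|\sigma(\xi)-\xi_\sigma|<\eps$ for a proportion at least $1-\eps$ of the $\sigma$.
\end{lem}

\begin{proof}
Take a subsystem as in Lemma \ref{clique}, indexed by $0,1,\dots,k,\infty$. For $1\le j\le k$ put
$$q_j=1+\frac{u_{0j}u_{j\infty}}{u_{0\infty}},\qquad
\zeta_j=\frac{u_{0j}u_{j\infty}u_{\infty0}}{u_{j0}u_{\infty j}u_{0\infty}}=-\frac1{t_j}\cdot\frac{1-q_j}{1-\bar q_j}.$$
The $q_j$ lie in a cyclotomic field, since cyclic products of length two and three are expressed by traces of the $c_I$.

For $J=\{j_1<\dots<j_s\}$, the product form of $b$ gives
$$\alpha_0(r_{j_1}\cdots r_{j_s}e_\infty)\,u_{\infty0}=u_{0\infty}u_{\infty0}\prod_{j\in J}q_j .$$
The left side is an algebraic integer. Both of its factors are off-diagonal entries of subsystems, so all its conjugates have modulus at most $4$. At each place of the field choose $J=\{j:|q_j|>1\}$, and sum over the places. The product formula shows that the Weil heights of the non-zero $q_j$ add up to at most $\log4$.

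By Amoroso--Dvornicich \cite{AD}, a non-zero element of a cyclotomic field is a root of unity or has height at least $(\log5)/12$. So all but at most ten of the $q_j$ are zero or roots of unity. For these $j$, the number $\zeta_j$ is a root of unity.

Now fix $\sigma$ and work with the positive matrix $(\sigma U)^{\xi_\sigma}$, rescaled so that $b_{j\infty}>0$ for $0\le j\le k$. It still has the product form, and $b_{0j}/\bar b_{0j}=\sigma(\zeta_j)/\xi_\sigma$. In the Hilbert space $W/\ker H$, let $P_j$ be the projection of $e_0$ onto the span of $e_{j+1},\dots,e_k,e_\infty$. The projection of $e_j$ onto the same span is $(b_{j\infty}/b_{0\infty})P_j$, so $H(P_j,e_j)$ is real. As $b_{0j}=H(P_{j-1},e_j)$, we obtain
$$|\im b_{0j}|\le\sqrt2\,\|P_{j-1}-P_j\|.$$
These differences are mutually orthogonal components of $e_0$, so $\sum_j(\im b_{0j})^2\le4$. Equivalently
$$\sum_{j=1}^k|\sigma(u_{0j}u_{j0})|\,|\sigma(\zeta_j)-\xi_\sigma|^2\le16 .$$

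Hence for some $j$ with $\zeta_j$ a root of unity, the $j$th term has mean at most $16/(k-10)$ over $\sigma$. The non-zero algebraic integer $u_{0j}u_{j0}$ has all conjugates at most $4$ in modulus. So for $\delta<1$, the proportion of them smaller than $\delta$ is at most $\log4/\log\delta^{-1}$. Choose $\delta$ small, then $k$ large, and take $\xi=\zeta_j$.
\end{proof}

To pass from approximate to exact positivity we use a standard equidistribution argument (cf.\ \cite{Bi}).

\begin{lem}\label{equi}
For each closed set $\mathcal C\subset(S^1)^N$ there is $\eps>0$ with the following property. If a proportion at least $1-\eps$ of the Galois conjugates of a torsion point lie within $\eps$ of $\mathcal C$, then all of them lie in $\mathcal C$.
\end{lem}

\begin{proof}
Otherwise there are torsion points $x_k\notin\mathcal C$ satisfying the hypothesis with $\eps\to0$. Pass to a subsequence along which each character is either eventually constant or has values of order tending to infinity. The characters of the first kind form a finitely generated group $\Lambda$. So the $x_k$ eventually lie in one coset $Z$ of $\Lambda^\perp$, on which $\Lambda$ takes values in a fixed cyclotomic field $E$.

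The conjugates of $x_k$ over $E$ lie in $Z$, and form a proportion at least $1/[E:\IQ]$ of all its conjugates. They become equidistributed in $Z$, because the trace from $E(\zeta)$ to $E$ of a root of unity $\zeta$ has modulus at most one. Hence $Z\subset\mathcal C$, a contradiction.
\end{proof}

\begin{lem}\label{local}
If all conjugates of all subsystems with at most $14$ members are positive, then $U$ generates a finite group.
\end{lem}

\begin{proof}
We use induction on $n$, and may assume $n>14$. The hypothesis is Galois invariant, so it suffices to show that $U$ is positive. Positivity of the joined pairs shows that the $H_{ii}$ are non-zero and of one sign, which we take to be positive. Every principal submatrix of $H$ of size at most $14$, in any distinguished basis, is then positive semi-definite.

After a braid we may assume that $D=\{1,\dots,n-1\}$ is connected. By induction it generates an irreducible finite reflection group. If this group has dimension at most $12$, then $H$ has rank at most $14$, and so $H\ge0$.

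Otherwise, by \cite{ST}, it is a symmetric group or a group $G(m,p,d)$. In either case $H_D$ is the Gram matrix of roots $h_i\in\IC^d$ of monomial reflections, with $d\ge13$. Each $h_i$ has at most two non-zero coordinates. By Lemma \ref{spread} we may assume that all $h_i$ have non-zero first coordinate. After rescaling, the roots $\epsilon_1-\epsilon_a$ for $2\le a\le d$ are then among them, where $\epsilon_a$ is the standard basis. Choose $y\in\IC^d$ whose inner products with these $d-1$ roots are those of $e_n$. It is unique up to adding a constant vector.

Let $S\ni1$ be a set of between $10$ and $13$ indices, and let $h_i$ be supported in $S$. Consider the subsystem formed by $e_i$, $e_n$ and the roots $\epsilon_1-\epsilon_a$ with $a\in S\setminus\{1\}$. It has at most $14$ members. If $e_n$ is joined to none of the others, then $y$ is constant on $S$. Otherwise the subsystem generates an irreducible finite reflection group of dimension at least $9$, so it has a monomial model of its own.

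In this second model the roots $\epsilon_1-\epsilon_a$ are again in standard position. To see this, recall that they are linearly independent, with squared length $2$ and mutual inner products $1$. A root of a diagonal reflection of this length could only give inner products of modulus $0$, $\sqrt2$ or $2$. So their supports are pairs which meet pairwise, and by independence they share an index. At most two have the same support, so their coordinates at the shared index all agree. The supports must then be distinct.

Thus $S$ labels coordinates of the second model. On these coordinates, the roots representing $e_i$ and $e_n$ agree with $h_i$ and $y$ up to constant vectors. In particular all but at most two of the $y_a$ with $a\in S$ are equal.

Fix one such set $S_0$ with ten elements, and normalise $y$ so that its common value there is zero. Adding three indices to $S_0$ shows that $y$ has at most two non-zero coordinates in all. Given $i\in D$, now take $S$ containing $S_0$ and the supports of $y$ and $h_i$. Both constant vectors must vanish. Comparing lengths, the root representing $e_i$ has no coordinates outside $S$. Therefore
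$$H(e_i,e_n)=\langle h_i,y\rangle,\qquad\|y\|^2\le H_{nn}.$$
These relations also hold when $e_n$ is joined to none of the others, for then $y=0$. So $H$ is a Gram matrix plus a non-negative diagonal matrix.
\end{proof}

\begin{prop}\label{long}
There is an $n_0$ such that every connected quasi-unipotent $U$ with finite orbit and $n>n_0$ has a shift generating a finite group.
\end{prop}

\begin{proof}
By Corollary \ref{par} we may assume $U$ is elliptic. To a matrix of size $s\le14$ attach the list of eigenvalues of the $c_I$, for all $I\subset\{1,\dots,s\}$. The lists of positive matrices form a compact subset $\mathcal C_s$ of a torus, and a shift multiplies a list by a scalar. Take $\eps$ as in Lemma \ref{equi} for these fourteen sets, and shift $U$ by the root of unity given by Lemma \ref{near}.

By Lemma \ref{equi}, each conjugate $U'$ of a subsystem of size at most $14$ now has the same list as some positive matrix. The two matrices have the same $t_i$, the same products $u_{ij}u_{ji}$ and the same principal minors. Both are Hermitian, and $u_{ij}u_{ji}=|b_{ij}|^2/\tau_i\tau_j$, so their $\tau_i$ agree up to one sign on each connected component. After changing these signs, their forms $H$ have the same principal minors. So $U'$ is positive, and Lemma \ref{local} applies.
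\end{proof}

\section{Arbitrary eigenvalues}

\begin{lem}\label{dense}
Every connected point of $X_n$ with finite orbit is in the Zariski closure of the set of connected quasi-unipotent points with finite orbit.
\end{lem}

\begin{proof}
Extend the representation to $\pi_1(Y)$ as in Step 1 of Theorem \ref{crit}. That construction used only irreducibility and finiteness of the orbit. Consider the representations $\rho$ of $\pi_1(Y)$, of the same dimension, with $\bigwedge^2(\rho(\gamma_i)-1)=0$ for the loops $\gamma_i$ around the $a_i$.

Esnault--Kerz \cite[\S5]{EK} prove that representations with quasi-unipotent monodromy at infinity are dense in any \emph{special} subscheme of the character variety. Special means that the completions of an integral model at its closed points are stable under open subgroups of the Galois group of a field of definition of $Y$. Our locus is special, because Galois takes $\gamma_i$ to a conjugate of a profinite power of itself, and this preserves the equations.

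Restriction to a fibre maps the locus to points of $X_n$ fixed by $\Gamma$. Since connectedness is an open condition, the lemma follows.
\end{proof}

\begin{lem}\label{mono}
The shifts of the matrices of monomial tuples form a closed subset of $X_n$. A monomial tuple of positive genus with finite orbit generates a finite group.
\end{lem}

\begin{proof}
There are finitely many choices for the underlying permutations. For each choice the tuples, modulo diagonal conjugation, form a torus $T$. (We allow a diagonal member to be the identity.) The characters of $T$ are generated by the diagonal entries $g_{aa}$ of words $g$ fixing an index $a$. These are eigenvalues, so they are integral over the ring of traces. The shift parameter $\xi$ equals some $-t_i$ if $d>1$, and is an eigenvalue of $c$ if $d=1$. So $\IC^*\times T\to X_n$ is a finite morphism, which proves the first assertion.

It also shows that a monomial tuple with finite orbit in $X_n$ has finite orbit modulo diagonal conjugation. The braid group is transitive on the factorisations of a given permutation into a given number of transpositions generating $\mathfrak S_d$ \cite{Kl}. In positive genus, one such factorisation is obtained from one of genus zero by repeating a transposition. So we may assume the first three members of the tuple lie over $(12)$.

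Apply any homomorphism $\IC^*\to\IQ$ to the non-zero matrix entries. We obtain a tuple with finite orbit, generating a subgroup $G\subset\IQ^d\rtimes\mathfrak S_d$. Its first three members are the reflections in hyperplanes $z_1-z_2=x,\ x',\ x''$. The braid $\beta_1$ acts by $(x,x')\mapsto(x',2x'-x)$, so finiteness forces $x=x'$. Similarly $x'=x''$.

The first two members now have product $1$. As in the Conway--Parker argument, braids can conjugate this pair by any element of the group generated by the rest, which is $G$. Conjugating by a translation $z\in G$ changes $x$ by $z_1-z_2$, so $z_1=z_2$ by the previous paragraph. By normality every translation in $G$ is a constant vector.

In particular the diagonal members of the tuple become trivial. The sum of the coordinates then vanishes on $G$, so $G$ contains no non-zero translation. As the homomorphism was arbitrary, the diagonal subgroup of the original group is torsion. Being finitely generated, it is finite.
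\end{proof}

\begin{proof}[Proof of the Main Theorem]
We have seen that each condition implies finiteness. Take $n_0$ from Proposition \ref{long}, and let $C$ be the largest of the bounds in Proposition \ref{size} for $n\le n_0$. By those results and Corollary \ref{par}, a connected quasi-unipotent point with finite orbit satisfies (i) or (iii). By \cite{ST} it therefore lies in one of the following subsets of $X_n$:
\begin{itemize}
\item the shifts of the finitely many tuples in the $34$ exceptional reflection groups;
\item the shifts of monomial tuples;
\item for $n\le n_0$, the points whose orbit has size at most $C$.
\end{itemize}
The first set is closed, because a shift scales the unit $t_1$. The second is closed by Lemma \ref{mono}. The third is the union of the fixed loci of the finitely many subgroups of index at most $C$, so it is closed and has finitely many components.

By Lemma \ref{dense}, every connected point with finite orbit lies in one of these sets. Finally Lemma \ref{mono} places the monomial tuples of positive genus in case (i).
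\end{proof}

\section{An example}

We now give a finite orbit with $n=7$ satisfying neither (i) nor (ii), so that $n_0\ge7$.

Let $t=e^{2\pi\ii\lambda}$ be a primitive fifth root of unity, with $0<\lambda<1$. Let $s_1,s_2,s_3$ be the pseudo-reflections of $\IC^3$ with matrix
$$\begin{pmatrix}t-1&1&0\\-t&t-1&1\\0&-t&t-1\end{pmatrix}.$$
They define the Burau representation of the four-string braid group, and $s_i^5=1$. The product $s_1s_2s_3$ has eigenvalues $t,\pm\ii t$, so the full twist acts by $t^4$. The invariant form $h$ has eigenvalues $2\sin\pi\lambda$ and $2\sin\pi\lambda\pm\sqrt2$. It is definite for $\lambda=\frac25,\frac35$, and indefinite for $\lambda=\frac15,\frac45$.

Put $s=s_1^{-2}s_2s_1^2$, and let $U$ be the matrix of the irreducible tuple
$$(s_1,\ s,\ s_2,\ s_3,\ s,\ s_2,\ s_3).$$
The full twist is $s_1^2\cdot s_2s_1^2s_2\cdot s_3s_2s_1^2s_2s_3$, and $s_1$ commutes with each of the three factors. So the product of the tuple is $s_1^{-5}t^4=t^{-1}$. On $W=\IC^7$, the map $c$ has a four-dimensional fixed space and a three-dimensional eigenspace $E$ with eigenvalue $t^{-1}$. The form $H$ restricted to $E$ is isometric to $h$.

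\emph{The orbit is finite.} The cyclic products lie in $\mathbb Z[t]$, and $U$ is positive for $\lambda=\frac25,\frac35$. By Theorem \ref{crit} and complex conjugation, it suffices to show that $U^t$ is positive for $\lambda=\frac15$. Its form
$$H'=e^{-\pi\ii/5}b+e^{\pi\ii/5}b^*$$
has rank four, so it is enough to find a positive definite principal block of size four.

Here all $\tau_i=e^{3\pi\ii/10}$. If $c_I$ has eigenvalues $e^{2\pi\ii\mu_j}$ with $\sum\mu_j=|I|/5$, then
$$\det H'_I=\prod_j2\sin\pi(\mu_j+\tfrac15).$$
For the four initial segments of the subsystem $(s_2,s_3,s_2,s_3)$ we can take the $\mu_j$ to be
$$(\tfrac15),\qquad(\tfrac1{30},\tfrac{11}{30}),\qquad(0,\tfrac1{20},\tfrac{11}{20}),\qquad(0,0,\tfrac1{15},\tfrac{11}{15}).$$
All of these lie in $(-\frac15,\frac45)$, so the four leading minors are positive.

\emph{The orbit is exceptional.} Suppose $U^\xi$ generates a finite group, so that all its conjugates are positive. For $\lambda=\frac15$, its form on $E$ is a real multiple of the indefinite form $h$. This multiple must vanish, so $\xi=t$. But $U^t$ contains the Burau triple with parameter $t^2$, which has an indefinite conjugate. Thus (i) fails.

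If $U^\xi$ were monomial of genus zero, then $\xi$ and the local monodromies of the rank one local system would be roots of unity. The group would be finite, so (ii) fails as well.

\section{Conclusion/Outlook}

We have shown that finite complex reflection groups and genus zero covers explain all finite orbits of irreducible tuples of pseudo-reflections, with finitely many exceptional families. When the local eigenvalues are roots of unity, finiteness is equivalent to integrality together with a positive shift at each Galois conjugate. For long tuples these shifts can be chosen to be the conjugates of a single root of unity, and a finite group appears.

We leave the following questions open.

\noindent
1) What is the least value of $n_0$? Section 7 shows that it is at least $7$. Our upper bound rests on Ramsey's theorem and a compactness argument, and gives no useful estimate.

\noindent
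2) What are the exceptional families? For $n=3$ they can be extracted from \cite{LT}, and in dimension two from \cite{BM}. Theorem \ref{crit} gives a finite test for any quasi-unipotent candidate.

\noindent
3) Is there a similar finiteness theorem when the rank of the $r_i-1$ is bounded by a fixed integer greater than one?

\end{document}
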